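\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[english]{babel}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zd}{\mathbb{Z}^d}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Rd}{\mathbb{R}^d}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\pcf}{\overrightarrow{p_c}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}

\begin{document}

\title[Flat facets and strict inequalities]{Flat facets and strict inequalities for first-passage percolation in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60K35, 82B43.}

\begin{abstract}
We consider first-passage percolation on $\Zd$, $d\ge2$, with integrable passage times whose law may have a large atom at the bottom of its support. We describe the flat facets created by this atom through the directional critical probabilities of oriented percolation, and we prove that the limit shape leaves these facets tangentially. We deduce that the strict comparison theorem of van den Berg and Kesten holds in every dimension without their assumption on oriented percolation. This was previously known in the plane.
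\end{abstract}

\maketitle

First-passage percolation on $\Zd$ has two quite different regimes when the passage times have a positive minimum $r$. If the edges with passage time $r$ are subcritical for oriented percolation, long paths cost more than $r$ per step, and geodesics can be improved by local surgery. This is how van den Berg and Kesten~\cite{BK93} proved that a more variable law has a strictly smaller time constant. If these edges percolate, some directions are travelled at the maximal speed and the limit shape has flat facets~\cite{DL}. The surgery then breaks down, since a geodesic could \emph{a priori} be a zigzag of long oriented stretches that leave no room for improvement.

For $d=2$, Marchand~\cite{Mar} extended the strict inequality to the second regime, and Auffinger and Damron~\cite{AD} proved that the limit shape is differentiable at the ends of its flat edges. Both arguments rely on the right edge of planar oriented percolation. Extending the comparison theorem to $d\ge3$ is one of the open questions in the book of Auffinger, Damron and Hanson~\cite[Chapter~2]{ADH}. To our knowledge it has remained open: later developments of the method, such as~\cite{Gor,Jac}, keep a subcriticality assumption.

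We answer this question, and we describe the flat facets with the help of a result of Garet and Marchand~\cite{GM}: percolation on an oriented graph has one critical probability for each direction, and each of these transitions is sharp. The assumption of~\cite{BK93} makes the fastest edges subcritical in all directions at once. We first show that they are always strictly subcritical in the directions given by the relevant supporting hyperplanes of the limit shape, however large their density is. This determines the flat facets and their tangent planes. Then we deduce that a geodesic in a non-flat direction is slow on a positive fraction of its length, which is enough for the surgery.

\section{The framework and the results}

\subsection{First-passage percolation}
Fix $d\ge2$. We write $|x|$ for the $\ell^1$ norm, $(e_1,\dots,e_d)$ for the canonical basis and $\un=e_1+\dots+e_d$. Integer parts of vectors are taken coordinatewise.

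The nearest-neighbor edges of $\Zd$ carry independent non-negative passage times $t_e$ with common law $\nu$. \emph{All laws in this paper have a finite mean.} We set $t(\gamma)=\sum_{e\in\gamma}t_e$ for a path $\gamma$, and we denote by $T(a,b)$ the infimum of $t(\gamma)$ over the paths from $a$ to $b$. The time constant
$$\mu(x)=\lim_{n\to\infty}\frac{\E\, T(0,\lfloor nx\rfloor)}n,\qquad x\in\Rd,$$
is a semi-norm which is invariant under the symmetries of the lattice. The shape theorem~\cite{CD,Kes} states that
\begin{equation}\label{shape}
\lim_{|z|\to\infty}\frac{T(0,z)-\mu(z)}{|z|}=0\quad\text{almost surely.}
\end{equation}
We set
$$r=\min\supp\nu,\qquad p=\nu(\{r\}),\qquad M=\mu(e_1),$$
and, \emph{unless otherwise stated, we assume that $r>0$}. Then geodesics exist, and $r|x|\le\mu(x)\le M|x|$. We say that $x$ is \emph{flat} if $\mu(x)=r|x|$. The limit shape is the unit ball of $\mu$, and its polar set is
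$$B^*=\{u\in\Rd:\ \forall x\in\Rd\quad\langle u,x\rangle\le\mu(x)\}.$$
For each $x$, there is some $u\in B^*$ with $\langle u,x\rangle=\mu(x)$.

It is classical that $e_1$ is not flat when $\nu$ is not a point mass. Indeed, if $T(0,ne_1)\le r(1+\kappa)n$, a geodesic has between $n$ and $(1+\kappa)n$ steps. The exponential growth rate of the number of such paths vanishes as $\kappa\to0$. Each of them is that fast with probability at most $e^{-cn}$, where $c>0$ is uniform for small $\kappa$.

\subsection{Oriented percolation in a given direction}
Under $\P_q$, the oriented edges $(z,z+e_i)$ are independently open with probability $q$. We write $0\to z$ if an open oriented path leads from $0$ to $z$. Following~\cite{GM}, we define for $v\in\Rd$
$$D_v=\sup\{\langle v,z\rangle:\ 0\to z\},\qquad p_c(v)=\sup\{q\in[0,1]:\ \P_q(D_v=\infty)=0\}.$$
Thus $p_c(\un)$ is the usual critical probability $\pcf(d)$, and $p_c(v)\ge1/d$ by path counting. Garet and Marchand extend the criterion of Duminil-Copin and Tassion~\cite{DT} to infinite sets on which a given subadditive function is bounded above. We use their result for a linear function.

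\begin{theo}[{\cite[Theorem~2.1]{GM}}]\label{thm:GM}
If $q<p_c(v)$, there exist $C,c>0$ such that $\P_q(D_v\ge n)\le Ce^{-cn}$ for every $n\ge1$.
\end{theo}

\subsection{Results}
A law $\tilde\nu$ on $[0,\infty)$ is \emph{more variable} than $\nu$ if $\int\phi\,d\tilde\nu\le\int\phi\,d\nu$ for every concave non-decreasing $\phi:[0,\infty)\to\R$. This holds in particular when $\tilde\nu$ is stochastically smaller than $\nu$. We denote by $\tilde\mu$ and $\tilde r$ the quantities associated with $\tilde\nu$. Note that $\tilde r\le r$, as is seen by taking $\phi=\min(\cdot,\tilde r)$.

Van den Berg and Kesten~\cite{BK93} proved that $\tilde\mu(e_1)<\mu(e_1)$ if $\tilde\nu\ne\nu$ is more variable than $\nu$, provided that either $r=0$ and $p<p_c(\Zd)$, or $r>0$ and $p<\pcf(d)$. Here $p_c(\Zd)$ is the threshold of unoriented bond percolation. Our main result removes the condition $p<\pcf(d)$ and identifies all the cases of equality.

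\begin{theo}\label{thm:main}
Let $d\ge2$ and $r>0$, and let $\tilde\nu\ne\nu$ be more variable than $\nu$. For every $x\in\Rd$,
$$\tilde\mu(x)<\mu(x)\iff\mu(x)>\tilde r|x|.$$
In particular, the inequality is strict in every direction that is not flat for $\nu$.
\end{theo}

\begin{coro}\label{cor:axis}
Let $d\ge2$, and let $\nu$ be any law with $\nu(\{0\})<p_c(\Zd)$. If $\tilde\nu\ne\nu$ is more variable than $\nu$, then $\tilde\mu(e_1)<\mu(e_1)$.
\end{coro}

The remaining condition is necessary, since $\mu$ vanishes when it fails~\cite{Kes}. Theorem~\ref{thm:main} rests on the following description of the flat directions. For $d=2$, the first point is a dual form of a theorem of~\cite{Mar}, and the second is due to~\cite{AD}.

\begin{theo}\label{thm:facet}
Let $d\ge2$ and $r>0$.
\begin{enumerate}
\item\label{it:1} A vector $x\in\R_+^d$ is flat if and only if $\langle v,x\rangle\le0$ for every $v$ such that $p<p_c(v)$.
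\item\label{it:2} If $x\ne0$ is flat and $u\in B^*$ satisfies $\langle u,x\rangle=\mu(x)$, then $\|u\|_\infty\le r$. In particular, $\mu$ is differentiable at every flat point with no zero coordinate, including those on the boundary of a facet.
\end{enumerate}
\end{theo}

\begin{coro}\label{cor:poly}
If $r>0$ and $\pcf(d)\le p<1$, the limit shape is not a polytope.
\end{coro}

\section{A renormalization estimate}

This section is a variant of the skeleton argument of Grimmett and Kesten~\cite{GK}. Let $\epsilon\in(0,1)$ and let $L$ be a large integer. A vertex $z$ is \emph{regular} if
$$|T(a,b)-\mu(b-a)|\le\epsilon L\quad\text{whenever }|a-z|\le3L\text{ and }|b-z|\le3L.$$
A \emph{chain} of length $m$ is a sequence of vertices $a_0=0,a_1,\dots,a_m$ with $|a_{i+1}-a_i|=L$ and $|a_i-a_j|\ge L$ for $i\ne j$. It is \emph{good} if at most $\epsilon m$ of the vertices $a_0,\dots,a_{m-1}$ are not regular.

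\begin{lemma}\label{lem:chain}
Fix $\epsilon$. For $L$ large enough and every $m\ge1$, all chains of length $m$ are good with probability at least $1-e^{-m}$.
\end{lemma}

\begin{proof}
Partition $\Zd$ into cubes with side $\lfloor L/d\rfloor$, and call a cube bad if it contains a vertex which is not regular. The probability $q_L$ that a cube is bad tends to $0$ as $L\to\infty$. To see this, apply~\eqref{shape} from each point of an $\epsilon'L$-net of the relevant region, with $\epsilon'$ much smaller than $\epsilon$, and use the triangle inequality; the size of the net does not depend on $L$.

A path with passage time at most $(6M+1)L$ has at most $(6M+1)L/r$ edges. So the state of a cube only depends on the edges within distance $C_0L$ of it, where $C_0$ does not depend on $L$.

The vertices of a chain lie in distinct cubes, and there are at most $C_1^m$ possible sequences of cubes. From any $\epsilon m$ distinct cubes, one can extract $\epsilon m/C_2$ cubes with independent states. Here $C_1$ and $C_2$ do not depend on $L$. The probability that some chain is not good is thus at most $(2C_1)^mq_L^{\epsilon m/C_2}$, which is less than $e^{-m}$ for large $L$.
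\end{proof}

We associate a chain with each geodesic $\gamma$ from $0$ to $z$. Set $a_0=0$. As long as $|z-a_i|\ge L$, let $a_{i+1}$ be the last vertex of $\gamma$ within distance $L$ of $a_i$. The construction stops at some index $m$, with
\begin{equation}\label{length}
|z|/L-1\le m\le T(0,z)/(rL).
\end{equation}
Set $\Delta_i=a_{i+1}-a_i$, and let $I$ be the set of indices $i<m$ such that $a_i$ is regular. We have $T(0,z)\ge\sum_{i\in I}(\mu(\Delta_i)-\epsilon L)$. If the chain is good, it follows that for every $u\in B^*$,
\begin{equation}\label{sum}
T(0,z)-\langle u,z\rangle\ge\sum_{i\in I}\bigl(\mu(\Delta_i)-\langle u,\Delta_i\rangle\bigr)-\epsilon(M+1)mL-ML.
\end{equation}
All the terms of the sum are non-negative.

\begin{coro}\label{cor:LD}
For $u\in B^*$ and $\delta>0$, there exist $C,c>0$ such that for every $n$,
$$\P\bigl(\exists z:\ |z|=n,\ T(0,z)\le\langle u,z\rangle-\delta n\bigr)\le Ce^{-cn}.$$
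\end{coro}

\begin{proof}
For such a $z$, we have $T(0,z)\le Mn$, so $n/L-1\le m\le Mn/(rL)$ by~\eqref{length}. Choose $\epsilon$ with $\epsilon(M+1)M/r\le\delta/2$, then $L$ as in Lemma~\ref{lem:chain}. For large $n$, inequality~\eqref{sum} shows that the chain is not good. It remains to sum $e^{-m}$ over $m\ge n/L-1$.
\end{proof}

\section{Links with oriented percolation}

\subsection{Subcritical directions give non-flat directions}
The next statement is the counterpart, in our setting, of the passage from directional sharpness to positive time constants in~\cite[Section~3]{GM}. It is simpler here, because the relevant paths have linear length.

\begin{prop}\label{prop:A}
If $p<p_c(v)$, $x\in\R_+^d$ and $\langle v,x\rangle>0$, then $x$ is not flat.
\end{prop}

\begin{proof}
Choose $\eta>0$ such that $q=\nu([r,r+\eta])<p_c(v)$, and declare an edge open if $t_e\le r+\eta$. By Theorem~\ref{thm:GM}, there exist $C\ge1$ and $c>0$ such that
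$$\forall z\in\Z_+^d\qquad\P_q(0\to z)\le Ce^{-c\langle v,z\rangle}.$$
Assume that $x$ is flat, with $|x|=1$, and set $x_n=\lfloor nx\rfloor$. Fix $\kappa\in(0,1)$. With probability tending to $1$,
$$T(0,x_n)\le r|x_n|+\min(r,\eta)\kappa n.$$
A path from $0$ to $x_n$ with $k_1$ steps in the directions $-e_i$ and $k_2$ edges that are not open has passage time at least $r|x_n|+2rk_1+\eta k_2$. So a geodesic has $k\le\kappa n$ steps of these two kinds. Removing them leaves $k+1$ edge-disjoint open oriented paths, possibly trivial. Their displacements $z_0,\dots,z_k\in\Z_+^d$ satisfy
$$\sum_i|z_i|\le2n\qquad\text{and}\qquad\sum_i\langle v,z_i\rangle\ge\langle v,x_n\rangle-k\|v\|_\infty.$$
The $z_i$ and the directions of the removed steps determine the endpoints of these paths. By the BK inequality~\cite{BK85}, the probability that they exist is at most
$$\sum_{k\le\kappa n}(2d)^k\binom{2n+d(k+1)}{d(k+1)}C^{k+1}\exp\bigl(ck\|v\|_\infty-c\langle v,x_n\rangle\bigr).$$
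If $\kappa$ is small enough, this tends to $0$, a contradiction.
\end{proof}

\subsection{Supporting hyperplanes give subcritical directions}
We now come to the central step. Let $u\in B^*$ and $v=u-r\un$. Along an oriented path of edges with passage time $r$, the quantity $\langle u,z\rangle-t(\gamma)$ equals $\langle v,z\rangle$, so it is clear that $\langle v,\cdot\rangle$ cannot grow linearly. The point is to exclude the critical case.

\begin{prop}\label{prop:B}
Let $u\in B^*$ with $\max_iu_i>r$, and set $v=u-r\un$. There exists $\eta>0$ such that $p<p_c(v+\eta\un)$. In particular, $p<p_c(v)$.
\end{prop}

By symmetry, we assume that $u_1>r$, that is $v_1>0$. Then $\mu(e_1)>r$, so $p<1$. Since $p_c(\cdot)\ge1/d$, we may also assume that $p>0$.

The idea is to allow the use of a few slower edges, and to show that this raises the value of $\langle u,z\rangle-t(\gamma)$ by a linear amount at almost no cost in probability. Choose $r'>r$ such that $\theta_0=\frac12\nu((r,r'])$ is positive. Then choose an integer $K\ge1$ with
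\begin{equation}\label{K}
Kv_1-(r'-r)\ge1,
\end{equation}
and set $\beta=\min(p,\theta_0)^{dK}$ and $\eta=\beta\theta_0/4$.

Let $\theta\in[0,\theta_0]$. An edge is \emph{open} if $t_e=r$. An edge with $t_e\in(r,r']$ is declared \emph{spare} with probability $\theta/(2\theta_0)$, independently of everything else. All other edges are \emph{closed}. The states of the edges are independent, with respective probabilities $p$, $\theta$ and $1-p-\theta\ge\theta_0$.

An oriented path is \emph{admissible} if it has no closed edge. The \emph{score} of an admissible path from $a$ to $b$ with $l$ spare edges is $\langle v,b-a\rangle-(r'-r)l$. Note that
\begin{equation}\label{score}
\text{the score is at most }\langle u,b-a\rangle-T(a,b).
\end{equation}
Fix $n\ge1$. For $k\ge0$, let $E_k$ be the event that some admissible path from $0$ has $n+kK$ edges and a score at least $k-\eta n$. Let $f_k(\theta)$ be its probability.

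As in~\cite{DT,GM}, we bound the number of pivotal edges from below by conditioning on an explored part of the cluster. We then compare this part with one of its translates. This last device is borrowed from Durrett's proof that the edge speed of planar oriented percolation is strictly increasing~\cite{Dur}, but no extremal path is needed here.

\begin{lemma}\label{lem:russo}
For $k\ge1$ and $\theta\in[0,\theta_0]$, we have $f_k'(\theta)\ge\beta n\,\bigl(f_{k-1}(\theta)-f_k(\theta)\bigr)$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:russo}]
Say that an edge is pivotal if $E_k$ occurs when this edge is made spare and fails when it is made closed. The event $E_k$ depends on finitely many edges, and turning a closed edge into a spare one cannot destroy it. So Russo's formula reads
$$f_k'(\theta)=\sum_e\P(e\text{ is pivotal}).$$
We call $\langle\un,z\rangle$ the level of $z$. Fix $j\in\{0,\dots,n-1\}$, and set $H_j=\{z\in\Z_+^d:|z|=j\}$ and $m=n+(k-1)K-j$. Let $V(z)$ be the best score of an admissible path from $0$ to $z$, and let $W(z)$ be the best score of an admissible path with $m$ edges starting from $z$. Both are $-\infty$ if there is no such path.

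$\bullet$ \emph{Translation.} Cutting a path at level $j$, we see that
$$E_{k-1}=\bigcup_{z\in H_j}\{V(z)+W(z)\ge k-1-\eta n\}.$$
The family $(V(z))_{z\in H_j}$ depends on the edges that start below level $j$. The families $(W(z))_{z\in H_j}$ and $(W(z+Ke_1))_{z\in H_j}$ are both independent of it, and they have the same law. Hence, if we set
$$A_z=\{V(z)+W(z+Ke_1)\ge k-1-\eta n\},$$
the union of the $A_z$ over $z\in H_j$ has probability $f_{k-1}(\theta)$. Consequently,
\begin{equation}\label{transl}
\sum_{z\in H_j}\P(A_z\setminus E_k)\ge f_{k-1}(\theta)-f_k(\theta).
\end{equation}

$\bullet$ \emph{Local modification.} Fix $z\in H_j$ and a configuration in $A_z\setminus E_k$. Consider the $dK$ oriented edges that end in $S=\{z+ie_1:1\le i\le K\}$. Make the $K-1$ edges with both ends in $S$ open, and make all the others closed. In particular, $e=(z,z+e_1)$ is closed.

In the new configuration, an admissible path from $0$ cannot enter $S$. It therefore uses no modified edge, and $E_k$ still fails. The modified edges start at levels $j,\dots,j+K-1$, so $V(z)$ and $W(z+Ke_1)$ are unchanged. If we now make $e$ spare, we can go from $0$ to $z$, then straight to $z+Ke_1$, then on for $m$ more steps. This gives an admissible path with $n+kK$ edges and with score
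$$V(z)+Kv_1-(r'-r)+W(z+Ke_1)\ge k-\eta n,$$
by~\eqref{K}. So $e$ is pivotal in the new configuration.

Resampling these $dK$ edges independently preserves the law of the configuration, and it produces the prescribed states with probability at least $\beta$. Thus
$$\P\bigl((z,z+e_1)\text{ is pivotal}\bigr)\ge\beta\,\P(A_z\setminus E_k).$$
We sum over $z\in H_j$ with~\eqref{transl}, and then over the $n$ values of $j$.
\end{proof}

\begin{proof}[End of the proof of Proposition~\ref{prop:B}]
Since $f_0$ is non-decreasing and
$$f_k(\theta)\ge\int_0^\theta\beta n\,e^{-\beta n(\theta-\theta')}f_{k-1}(\theta')\,d\theta'$$
by Lemma~\ref{lem:russo}, an induction gives $f_k(\theta)\ge f_0(0)\,\P(N_{\beta n\theta}\ge k)$, where $N_\lambda$ denotes a Poisson variable with mean $\lambda$. Take $\theta=\theta_0$, so that the mean is $4\eta n$, and take $k=\lceil2\eta n\rceil$. For large $n$, we get $f_0(0)\le2f_k(\theta_0)$.

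By~\eqref{score}, on $E_k$ there is a vertex $z$ with $|z|=n+kK$ and $T(0,z)\le\langle u,z\rangle-\eta n$. As $n+kK=O(n)$, Corollary~\ref{cor:LD} shows that $f_0(0)\le Ce^{-cn}$. There is no spare edge when $\theta=0$, so this yields
$$\P_p(0\to z)\le Ce^{-c|z|}\quad\text{for every }z\in\Z_+^d\text{ with }\langle v+\eta\un,z\rangle\ge0.$$
Choose $q\in(p,1)$ with $q/p<e^c$. An oriented path from $0$ to $z$ has $|z|$ edges. Keeping each open edge with probability $p/q$, we obtain $\P_p(0\to z)\ge(p/q)^{|z|}\P_q(0\to z)$. So $\P_q(0\to z)$ is summable over the above set of vertices, and $D_{v+\eta\un}$ is $\P_q$-almost surely finite. Hence $p<q\le p_c(v+\eta\un)$. The last assertion follows from $D_v\le D_{v+\eta\un}$.
\end{proof}

\subsection{The flat facets}

\begin{proof}[Proof of Theorem~\ref{thm:facet}]
$\bullet$ Proof of~\eqref{it:1}. The condition is necessary by Proposition~\ref{prop:A}. Conversely, assume that $x\in\R_+^d$ is not flat, and take $u\in B^*$ with $\langle u,x\rangle=\mu(x)>r|x|$. Then $\max_iu_i>r$, and $v=u-r\un$ satisfies $\langle v,x\rangle>0$. By Proposition~\ref{prop:B}, $p<p_c(v)$.

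$\bullet$ Proof of~\eqref{it:2}. We have $u_ix_i\ge0$ for each $i$: otherwise, changing the sign of $u_i$ would give some $u'\in B^*$ with $\langle u',x\rangle>\mu(x)$. Using reflections, we can thus assume that $x,u\in\R_+^d$. Then $v=u-r\un$ satisfies $\langle v,x\rangle=0$. If $\max_iu_i>r$, Proposition~\ref{prop:B} gives $\eta>0$ with $p<p_c(v+\eta\un)$. Since $\langle v+\eta\un,x\rangle>0$, Proposition~\ref{prop:A} shows that $x$ is not flat, a contradiction. So $\|u\|_\infty\le r$.

If all the coordinates of $x$ are positive, the equality $\langle u,x\rangle=r|x|$ then forces $u=r\un$. The convex function $\mu$ has a single subgradient at $x$, so it is differentiable there.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:poly}]
Averaging over the permutations of the coordinates shows that $u=(\mu(\un)/d)\un$ belongs to $B^*$. If $\un$ were not flat, Proposition~\ref{prop:B} would give $p<p_c(\un)=\pcf(d)$. So $\un$ is flat, whereas $e_1$ is not. The last flat point $x$ of the segment from $\un$ to $e_1$ has positive coordinates. At this point, $\mu$ is differentiable with gradient $r\un$, but it does not coincide with $\langle r\un,\cdot\rangle$ on any neighborhood of $x$. This is impossible for the maximum of finitely many linear forms.
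\end{proof}

\section{The strict inequality}

\subsection{Ties along geodesics}
Fix $x\in\Rd$ with $|x|=1$, and set $x_n=\lfloor nx\rfloor$. For an edge $e$ and $s\in[0,\infty]$, let $T_n^{e,s}$ be the value of $T(0,x_n)$ when $t_e$ is replaced by $s$. The variable $\xi_e^n=T_n^{e,\infty}-T_n^{e,0}$ does not depend on $t_e$. Distinguishing the paths that use $e$ from the others, we get
\begin{equation}\label{xi}
T_n^{e,s}=T_n^{e,0}+\min(s,\xi_e^n).
\end{equation}
Thus $\xi_e^n$ is the passage time at which it becomes indifferent to use $e$ or not.

\begin{prop}\label{prop:ties}
Assume that $x$ is not flat. For every $s\in\supp\nu$ with $s>r$ and every $\eta>0$,
$$\liminf_{n\to\infty}\frac1n\sum_e\P(|\xi_e^n-s|\le\eta)>0.$$
\end{prop}

\begin{proof}
We follow the principle of the modification argument of~\cite{BK93}: build a fast lane along a slow portion of a geodesic, and put a tie on it. Theorem~\ref{thm:facet} provides the slow portions.

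Take $u\in B^*$ with $\langle u,x\rangle=\mu(x)>r$, so that $\|u\|_\infty>r$, and set $h(z)=\mu(z)-r|z|$. The functions $h$ and $\mu-\langle u,\cdot\rangle$ are continuous, non-negative and positively homogeneous. By Theorem~\ref{thm:facet}\eqref{it:2}, their only common zero is the origin. So there exists $\delta\in(0,1)$ such that
\begin{equation}\label{alt}
\forall z\in\Rd\qquad\max\bigl(h(z),\mu(z)-\langle u,z\rangle\bigr)\ge\delta|z|.
\end{equation}
We will choose $\rho\in(0,1)$ small in terms of $\delta,d,M,s$. We then set
$$\epsilon=\min\Bigl(\rho\delta,\ \frac{\delta}{8(M+3)}\Bigr),$$
and we finally take $L$ large. The constants in $O(\cdot)$ only depend on $d$, $M$ and $s$.

\medskip
1. Call a pair of vertices $(a,b)$ \emph{slow} if $|b-a|=L$, $h(b-a)\ge\delta L$, $a$ is regular and
\begin{equation}\label{ongeo}
T(0,x_n)=T(0,a)+T(a,b)+T(b,x_n).
\end{equation}
Consider the chain of a geodesic from $0$ to $x_n$. For large $n$, its length satisfies $m\ge n/(2L)$. With probability tending to $1$, this chain is good and $T(0,x_n)\le\langle u,x_n\rangle+\epsilon n$. Let $J$ be the set of $i\in I$ such that $h(\Delta_i)<\delta L$. By~\eqref{sum} and~\eqref{alt},
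$$\delta L\,|J|\le\epsilon n+\epsilon(M+1)mL+ML\le\epsilon(M+3)mL+ML.$$
So $|J|\le m/4$ for large $n$, and $|I\setminus J|\ge m/2$. The pairs $(a_i,a_{i+1})$ with $i\in I\setminus J$ are slow. Therefore, for large $n$,
\begin{equation}\label{many}
\sum_{a,b}\P\bigl((a,b)\text{ is slow}\bigr)\ge\frac n{8L}.
\end{equation}

\medskip
2. Fix $a$ and $b$ such that $\Delta=b-a$ satisfies $|\Delta|=L$ and $h(\Delta)\ge\delta L$. We describe a modification of the passage times which only depends on $(a,b)$. Up to reflections, we can assume that $\Delta\in\Z_+^d$.

Take an oriented path from $a$ to $b$ whose $i$-th vertex is $a+\frac iL\Delta+O(1)$, and let $z$ be its vertex of index $\lfloor L/2\rfloor$. Insert after $z$ a step $e_1$ and a step $e_2$, and translate the rest of the path accordingly. We get an oriented path $\pi=(\pi_0,\dots,\pi_{L+2})$ from $a$ to $b+e_1+e_2$. Set $e=\{z,z+e_1\}$, and let $R$ be the set of vertices within distance $\rho L$ of $z$. We define new passage times $t^*$ as follows:
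\begin{itemize}
\item the edges of $\pi$ and the edge $\{z+e_2,z+e_1+e_2\}$ are called \emph{fast} and receive the value $r$;
\item every other edge with an endpoint in $R$ receives the value $s$;
\item the remaining edges are not modified.
\end{itemize}
We write $T^*$ for the associated distances. All the new passage times are at least $r$, so each portion of $\pi$ is a geodesic for $t^*$.

Let $U$ be the set of endpoints of the modified edges. Define $\alpha(\pi_i)=\min(i/L,1)$, and $\alpha(y)=1/2$ for $y\in U\setminus\pi$. For large $L$, each $y\in U$ is within distance $3L$ of $a$, and
\begin{equation}\label{alpha}
y=a+\alpha(y)\Delta+O(\rho L).
\end{equation}
In steps 3 and 4, we assume that $(a,b)$ is slow for the original passage times, and we prove that $\xi_e^n=s$ for the new ones.

\medskip
3. Only the edges that touch $R$ can have become slower. A path can be rerouted inside $R$ between its first and last visits to $R$, so $T^*\le T+O(\rho L)$. Set $\Theta=T(0,a)+T(b,x_n)$. Using $\pi$, and the regularity of $a$ to bound $T(b+e_1+e_2,b)$, we get
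\begin{equation}\label{upper}
T^*(0,x_n)\le\Theta+rL+O(\rho L).
\end{equation}
Call a path $\sigma$ from $0$ to $x_n$ \emph{competitive} if $t^*(\sigma)\le T^*(0,x_n)+s$. If $\sigma$ avoids $U$, then by~\eqref{ongeo},
$$t^*(\sigma)\ge\Theta+T(a,b)\ge\Theta+rL+(\delta-\epsilon)L.$$
So, for small $\rho$, a competitive path meets $U$. Let $y$ and $y'$ be its first and last vertices in $U$. It uses no modified edge before $y$ or after $y'$. From~\eqref{ongeo},~\eqref{alpha} and the regularity of $a$, we obtain
\begin{align*}
T(0,y)&\ge T(0,a)+T(a,b)-T(y,b)\ge T(0,a)+\alpha(y)\mu(\Delta)-O(\rho L),\\
T(y',x_n)&\ge T(b,x_n)+T(a,b)-T(a,y')\\
&\ge T(b,x_n)+(1-\alpha(y'))\mu(\Delta)-O(\rho L).
\end{align*}
The portion of $\sigma$ between $y$ and $y'$ costs at least $r|y'-y|\ge r(\alpha(y')-\alpha(y))L-O(\rho L)$. Adding the three bounds gives
$$t^*(\sigma)\ge\Theta+rL+\bigl(\alpha(y)+1-\alpha(y')\bigr)h(\Delta)-O(\rho L).$$
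We compare with~\eqref{upper} and use $h(\Delta)\ge\delta L$. If $\rho$ is small enough, then $\alpha(y)\le1/4$ and $\alpha(y')\ge3/4$. Thus, \emph{for every competitive path, $y$ lies on $\pi$ before $z$, and $y'$ lies on $\pi$ after $z+e_1+e_2$}.

\medskip
4. Let $T^*_e$ be the infimum of $t^*(\sigma)$ over the paths from $0$ to $x_n$ that avoid $e$. We claim that
\begin{equation}\label{tie}
T^*_e=T^*(0,x_n)+s-r.
\end{equation}

$\bullet$ Take a geodesic for $t^*$, and replace its portion between $y$ and $y'$ by that of $\pi$. This does not increase its passage time. Then go from $z$ to $z+e_1+e_2$ through $z+e_2$ instead of $z+e_1$. The new path avoids $e$ and costs $s-r$ more, which gives the upper bound.

$\bullet$ For the lower bound, it is enough to consider a competitive path $\sigma$ that avoids $e$. Let $U_1$ be the set of vertices of $\pi$ up to $z$, and let $U_2$ consist of $z+e_2$ and of the other vertices of $\pi$. Every fast edge except $e$ has both ends in $U_1$ or both ends in $U_2$. Between $y$ and $y'$, the path $\sigma$ contains a subpath $\sigma'$ from some $w\in U_1$ to some $w'\in U_2$ with no other vertex in $U_1\cup U_2$. This subpath has no fast edge. Let us check that
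\begin{equation}\label{bypass}
t^*(\sigma')\ge r|w'-w|+s-r.
\end{equation}
This is clear if $\sigma'$ contains a modified edge, whose value is then $s$. Otherwise $\sigma'$ does not meet $R$, so $w=\pi_i$ and $w'=\pi_j$ with $j-i\ge2\rho L$. Then $w'-w=\frac{j-i}L\Delta+O(1)$, and $h(w'-w)\ge2\rho\delta L-O(1)$. Since $a$ is regular and $\epsilon\le\rho\delta$,
$$t^*(\sigma')\ge T(w,w')\ge r|w'-w|+\rho\delta L-O(1),$$
which gives~\eqref{bypass} for large $L$.

The portion of $\sigma$ between $y$ and $y'$ thus costs at least $r|y'-y|+s-r$. Replacing it by the corresponding portion of $\pi$ saves at least $s-r$. This proves~\eqref{tie}.

Since $t^*_e=r$, formulas~\eqref{xi} and~\eqref{tie} show that, for the passage times $t^*$, we have $\xi_e^n-\min(r,\xi_e^n)=s-r>0$. Hence $\xi_e^n=s$.

\medskip
5. The parameter $L$ is now fixed. Let $N$ be an upper bound on the number of modified edges, and resample these edges independently. As $r$ and $s$ belong to $\supp\nu$, all the new values are within $\eta/(2N)$ of those of $t^*$ with probability at least some $c>0$, which does not depend on $a$, $b$ or $n$. In that case, $T_n^{e,0}$ and $T_n^{e,\infty}$ are within $\eta/2$ of their values for $t^*$. Resampling preserves the law of the configuration, so the edge $e=e(a,b)$ satisfies
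$$\P(|\xi_e^n-s|\le\eta)\ge c\,\P\bigl((a,b)\text{ is slow}\bigr).$$
Each edge is associated with a bounded number of pairs $(a,b)$, and we conclude with~\eqref{many}.
\end{proof}

\subsection{Interpolation between the two laws}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $\tilde\mu(x)\ge\tilde r|x|$, the condition is necessary. Assume conversely that $\mu(x)>\tilde r|x|$, with $|x|=1$.

$\bullet$ We start with an identity that does not require positive passage times. For $\xi\ge0$, set
$$g(\xi)=\int\min(s,\xi)\,d\nu(s)-\int\min(s,\xi)\,d\tilde\nu(s).$$
This function is continuous, and it is non-negative because $\tilde\nu$ is more variable than $\nu$. For $\lambda\in[0,1]$, let $\nu_\lambda=(1-\lambda)\nu+\lambda\tilde\nu$, with associated expectation $\E_\lambda$ and time constant $\mu_\lambda$. Restrict the paths to a finite box $\Lambda$ containing $0$ and $x_n$, and denote by $T_\Lambda$ and $\xi^n_{e,\Lambda}$ the corresponding variables. The map $\lambda\mapsto\E_\lambda T_\Lambda(0,x_n)$ is a polynomial, and~\eqref{xi} gives
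$$\frac d{d\lambda}\E_\lambda T_\Lambda(0,x_n)=-\sum_e\E_\lambda\,g(\xi^n_{e,\Lambda}).$$
In particular, $\mu_\lambda(x)$ is non-increasing in $\lambda$, and we recover the weak inequality $\tilde\mu\le\mu$ of~\cite{BK93}. We integrate in $\lambda$, let $\Lambda$ increase to $\Zd$, divide by $n$ and let $n$ go to infinity. Two applications of Fatou's lemma give
\begin{equation}\label{fatou}
\mu(x)-\tilde\mu(x)\ge\int_0^1\liminf_{n\to\infty}\frac1n\sum_e\E_\lambda\,g(\xi_e^n)\,d\lambda.
\end{equation}

$\bullet$ Assume that $\tilde r>0$. For $\lambda\in(0,1)$, the support of $\nu_\lambda$ is $\Sigma=\supp\nu\cup\supp\tilde\nu$, whose minimum is $\tilde r$. The function $g$ vanishes on $[0,\tilde r]$, is affine on each interval that does not meet $\Sigma$, and is constant beyond $\sup\Sigma$. It is not identically zero, since its right derivative is $\xi\mapsto(\nu-\tilde\nu)((\xi,\infty))$. So there exist $s\in\Sigma$ with $s>\tilde r$, and $\eta>0$, such that $g$ is bounded away from $0$ on $[s-\eta,s+\eta]$.

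Suppose that $\tilde\mu(x)=\mu(x)$. Then $\mu_\lambda(x)=\mu(x)>\tilde r$ for every $\lambda\in(0,1)$, so $x$ is not flat for $\nu_\lambda$. By Proposition~\ref{prop:ties} applied to $\nu_\lambda$, the integrand in~\eqref{fatou} is positive on $(0,1)$. This is a contradiction.

$\bullet$ Assume finally that $\tilde r=0$. By Strassen's theorem (see~\cite{Str} and~\cite{BK93}), there is a pair $(t,\tilde t)$ with marginals $\nu$ and $\tilde\nu$ such that $\E[\tilde t\mid t]\le t$. For $\kappa\in(0,1)$, let $\hat\nu$ be the law of $\hat t=\kappa t+(1-\kappa)\tilde t$. For concave non-decreasing $\phi$, concavity and Jensen's inequality give
$$\E\,\phi(\tilde t)\le\kappa\,\E\,\phi(t)+(1-\kappa)\,\E\,\phi(\tilde t)\le\E\,\phi(\hat t)\le\E\,\phi(t).$$
So $\tilde\nu$ is more variable than $\hat\nu$, which is more variable than $\nu$. If $\kappa$ is small, the minimum $\hat r$ of the support of $\hat\nu$ satisfies $0<\kappa r\le\hat r<r\le\mu(x)$. The previous case applies to $\hat\nu$, and its time constant $\hat\mu$ satisfies $\tilde\mu(x)\le\hat\mu(x)<\mu(x)$.
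\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:axis}]
The case $r=0$ is covered by~\cite{BK93}. If $r>0$ and $\nu$ is not a point mass, then $\mu(e_1)>r\ge\tilde r$. If $\nu=\delta_r$, then $\tilde\nu\ne\delta_r$ has mean at most $r$, so $\tilde r<r=\mu(e_1)$. In both cases, Theorem~\ref{thm:main} applies.
\end{proof}

\end{document}
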